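# Convex bodies under fractional mean curvature flow shrink to points that need not be round

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle whether the Gage–Hamilton–Huisken theorem holds for the fractional mean curvature flow, for every dimension $n\ge2$ and every $s\in(0,1)$. Every convex body becomes smooth and uniformly convex at once, and stays so until it shrinks to a point. However, for every $s$, all sufficiently flat convex bodies collapse with a slab as their blow-up. Every round cylinder also occurs as a blow-up. Finally, nonspherical compact convex self-shrinkers exist throughout the range $s_*(n)<s<1$ in which the sphere is linearly stable.

## 1. Introduction

Fix $n\ge2$ and $0<s<1$, and put $\alpha=1+s$. The fractional mean curvature flow moves the boundary of a set $K\subset\mathbb R^n$ by
$$\partial_tX=-H\nu,\qquad H(X)=\mathrm{PV}\!\int_{\mathbb R^n}\frac{\chi_{K^c}(Y)-\chi_K(Y)}{|X-Y|^{n+s}}\,dY,$$
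where $\nu$ is the outer unit normal.

Under the classical flow, convex bodies shrink to round points [H1, GH], and the sphere is the only compact convex self-shrinker [AL, H2]. The fractional analogue was expected to hold. Cinti, Sinestrari and Valdinoci [CSV2] expected it "at least if $s$ is suitably close to 1"; see also the introduction of [JL1].

### Previous results

Convexity is preserved [CNR], and classical solutions exist for a short time from $C^{1,1}$ data [JL1]. Upper bounds for the existence time of smooth convex solutions are in [CCC]. Nonconvex sets can form neckpinches [CSV1].

For the *volume-preserving* flow, convex $C^{1,1}$ sets stay smooth and converge to balls [CSV2, CN2, JL2]. Julin and La Manna [JL2] point out that their regularity argument applies in more general settings.

For the unconstrained flow, the best results on the shape at extinction are due to Cesaroni and Novaga [CN1], and they are local. Put
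$$s_*(n)=\tfrac12\big(\sqrt{n^2+6n+1}-n-1\big).$$
They show that the sphere is stable under small $C^{2,\eta}$ perturbations for $s>s_*(n)$ and unstable for $s<s_*(n)$. They also construct nonspherical convex shrinkers for $s$ close to $s_*(n)$.

This leaves open whether convex bodies shrink to points at all. It also leaves open whether the classical roundness and rigidity theorems hold for $s$ near $1$.

### New results

A *convex body* is a compact convex set with nonempty interior. A *convex solution starting from $K$* is a family of convex bodies $K_t$, with boundaries $\Sigma_t$, that solves the flow smoothly for $t>0$ and tends to $K$ in the Hausdorff metric as $t\downarrow0$.

**Theorem 1 (contraction to a point).** *Every convex body $K$ starts a unique maximal convex solution, defined for $0<t<T=T(K)<\infty$. Each $\Sigma_t$ has positive principal curvatures, and $K_t$ shrinks to a point $X_K$, with*
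$$\operatorname{diam}K_t\le C_K(T-t)^{\frac{1-s}{2(1+s)}}.$$
*If $K^j\to K$ in the Hausdorff metric, then $T(K^j)\to T(K)$, and $K^j_t\to K_t$ smoothly for $0<t<T(K)$. Moreover,*
$$T(K+L)^{1/\alpha}\ge T(K)^{1/\alpha}+T(L)^{1/\alpha},$$
*and $t^{s/\alpha}H$ is nondecreasing in $t$ at fixed normal direction.*

Write $X=(x,y)\in\mathbb R^p\times\mathbb R^q$ with $p+q=n$, and let $\mathcal Z_a=\{|x|\le a\}$. This cylinder has curvature $c_pa^{-s}$. The constant $c_p$ is positive even for the slab, $p=1$. The cylinder that disappears at time $T$ has radius
$$a(t)=\big(\alpha c_p(T-t)\big)^{1/\alpha}.$$
Let $w(K)$ denote the minimal width of $K$.

**Theorem 2 (roundness fails for every $s$).** *There is $\Lambda=\Lambda(n,s)$ with the following properties.*

*(a) Let $p=1$, and let $K$ be any convex body containing an $(n-1)$-dimensional disc of radius $\Lambda w(K)$. Then $(K_t-X_K)/a(t)$ converges to a slab of width $2$ as $t\uparrow T$. The set of convex bodies with this behaviour is open.*

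*(b) Let $2\le p\le n-1$. Let $K$ be invariant under $O(p)\times\{\pm I\}$ and contain $\{0\}\times B^q_{\Lambda w(K)}$. Then $K_t/a(t)$ converges to $\mathcal Z_1$.*

*Convergence is in the local Hausdorff sense. In both cases, for every $\beta>1/2$ and all $t$ close to $T$, the body $K_t$ contains a $q$-dimensional disc of radius $(T-t)^\beta$, whereas $w(K_t)=O((T-t)^{1/\alpha})$.*

For example, in the plane every convex curve with diameter at least $2\Lambda$ times its width becomes infinitely eccentric, however close $s$ is to $1$ (with $\Lambda$ depending on $s$).

**Theorem 3 (rigidity fails in the whole stable range).** *Let $s_*(n)<s<1$ and $1\le p\le n/2$. There is a smooth, uniformly convex, $O(p)\times O(n-p)$-invariant body that is not a ball and satisfies $H=X\cdot\nu/\alpha$. Hence there are at least $\lfloor n/2\rfloor$ noncongruent nonspherical compact convex self-shrinkers.*

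The mechanism behind Theorem 2 is that the curvature along the axis of a collapsing cylinder grows at most like $a^{-s-o(1)}$. The scale-invariant rate is $a^{-1}$, so flatness improves because $s<1$. Theorem 3 then follows by counting fixed point indices, using the stability theorem of [CN1]. We do not classify all blow-ups or all convex shrinkers.

## 2. Preliminaries

Constants $c,C>0$ depend only on $n$ and $s$ unless stated otherwise. We write $J=|X-Y|^{-n-s}$. The second fundamental form $A\ge0$ of $\Sigma=\partial K$ is extended by zero in the normal direction.

For $X\in\Sigma$, let $\Pi\supset K$ be the supporting half-space at $X$, and let $\ell(X,\omega)$ be the length of the chord $K\cap(X+\mathbb R\omega)$. Polar coordinates at $X$ give the standard formulas
$$H(X)=2\int_{\Pi\setminus K}J\,dY=\frac1s\int_{S^{n-1}}\ell(X,\omega)^{-s}\,d\omega=\frac2s\int_\Sigma (Y-X)\cdot\nu_Y\,J\,dY.\tag{2.1}$$
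We use the first two expressions for nonsmooth convex bodies as well. Put
$$S(X)=\int_\Sigma|\nu_X-\nu_Y|^2J\,dY.$$
On $\partial\mathcal Z_1$ we have $|\nu_X-\nu_Y|^2=2(Y-X)\cdot\nu_Y$, so $S=sc_p$ there.

Every smooth convex boundary satisfies
$$0\le(Y-X)\cdot\nu_Y\le|X-Y||\nu_X-\nu_Y|,\qquad\int_{\Sigma\cap B_\rho(X)}(1+\rho\operatorname{tr}A)\le C\rho^{n-1}.\tag{2.2}$$
For the second bound, note that $Y\mapsto Y+\rho\nu_Y$ has Jacobian at least $1+\rho\operatorname{tr}A$. It maps $\Sigma\cap B_\rho(X)$ injectively into the part of a convex hypersurface lying in $B_{2\rho}(X)$.

**Lemma 2.1.** *Let $X\in\Sigma$. Suppose that $\operatorname{osc}\nu\le\frac12$ and $A\le M/\rho$ on $\Sigma\cap B_{2\rho}(X)$. Then, with $C=C(M)$, for all $Y\in\Sigma$ and $r\ge\rho$,*
$$|\nu_X-\nu_Y|\le\frac{C|X-Y|}{\rho},\quad H(X)\le C\rho^{-s},\quad S(X)\le C\rho^{-\alpha},\quad\Big|\mathrm{PV}\!\int_{\Sigma\cap B_r(X)}(Y-X)J\Big|\le C\rho^{-s}.$$

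*Proof.* By convexity, $\Sigma\cap B_\rho(X)$ is a graph over a star-shaped part of the tangent plane that contains the disc of radius $\rho/2$. The graph function $v$ satisfies $|\nabla v(z)|\le\min(1,C|z|/\rho)$. This gives the first bound, and (2.2) gives the next two.

Over the disc, $(Y-X)J\,dY$ equals the odd term $z|z|^{-n-s}dz$ plus $O(\rho^{-1}|z|^{2-n-s})\,dz$. The rest of the last integral is bounded by (2.2). ∎

### Short-time existence

We use the following result of Julin and La Manna [JL1, Main Theorem and Theorem 5.1].

**(ST)** *Every compact set with $C^{1,1}$ boundary starts a classical solution that is smooth for small $t>0$. For convex bodies with given bounds on diameter and principal curvatures, the existence time and the $C^m$ bounds at positive times are uniform.*

The uniformity in [JL1] holds on $C^{1,\beta}$-neighbourhoods for suitable $\beta\in(s,1)$. The class just described is precompact in that topology, up to translations.

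### Comparison

Suppose $E_t\subset\operatorname{int}G_t$, and let $Z\in\partial E_t$ and $Z'\in\partial G_t$ be a closest pair. The translate $E_t+Z'-Z$ touches $G_t$ from inside, so $H_{G_t}(Z')\le H_{E_t}(Z)$. Hence the distance between the boundaries is nondecreasing if $G_t$ is a solution and $E_t$ recedes with speed at least its curvature. This is the usual comparison principle. Non-strict inclusions are handled by using the dilated solutions $\lambda G_{t/\lambda^\alpha}$ and letting $\lambda\downarrow1$.

Let $K=\sum\lambda_iK^i$ be a convex Minkowski combination of convex bodies. Let $Z=\sum\lambda_iX_i$, where the points $X_i\in\partial K^i$ have a common outer normal. Then $\ell_K(Z,\omega)\ge\sum\lambda_i\ell_{K^i}(X_i,\omega)$ for almost every $\omega$. Since $\ell^{-s}$ is convex and decreasing in $\ell$,
$$H_K(Z)\le\sum\lambda_iH_{K^i}(X_i).\tag{2.3}$$
So a Minkowski combination of solutions recedes with speed at least its curvature. Comparison gives the following.

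**Lemma 2.2.** *Let $K_t,L_t,M_t$ be convex solutions and $0\le\lambda\le1$. If $(1-\lambda)K_0+\lambda L_0\subset M_0$, then $(1-\lambda)K_t+\lambda L_t\subset M_t$ as long as all three exist.*

The same argument recovers the preservation of convexity [CNR] for the solutions $E_t$ given by (ST). Apply (2.3) with every $K^i=\operatorname{conv}E_t$ and with $X_i\in\partial E_t$, and use $H_{\operatorname{conv}E_t}(X_i)\le H_{E_t}(X_i)$. If $E_0$ is convex, comparison gives $\operatorname{conv}E_t\subset E_t$.

## 3. A local curvature estimate

Let $e$ be a unit principal direction at $X$, with principal curvature $k$. Along the flow, the normal curvature in the direction $e$ has time derivative
$$\dot k=\nabla^2_\Sigma H(e,e)+Hk^2.$$
We estimate this with a nonlocal Simons identity. Identities of this type appear in [DTV].

**Lemma 3.1.** *Put $f(Y)=e\cdot\nu_Y$. For every $\rho>0$,*
$$\dot k\le Hk^2+Sk+2\,\mathrm{PV}\!\!\int_{\Sigma\cap B_\rho(X)}\!\!\big(A_Y(e,e)-k\big)J+CH\sup_{Y\in\Sigma\cap B_\rho(X)}\frac{f(Y)^2}{|X-Y|^2}+C\rho^{-2-s}.\tag{3.1}$$

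*Proof.* Let $J_\varepsilon(Z)=(|Z|^2+\varepsilon)^{-(n+s)/2}$ and $V=(\chi_{K^c}-\chi_K)*J_\varepsilon$. Then $DV(X)=2\int_\Sigma\nu_YJ_\varepsilon(Y-X)\,dY$. Therefore
$$\nabla^2_\Sigma V(e,e)=-2\int_\Sigma f\,\partial_eJ_\varepsilon-2A_X(e,e)\int_\Sigma\nu_X\cdot\nu_Y\,J_\varepsilon .$$
Write $e=e^\top+f\nu$ at $Y$, and integrate the tangential part by parts using
$$\operatorname{div}_\Sigma(fe^\top)=A(e,e)-f^2\operatorname{tr}A.\tag{3.2}$$
Letting $\varepsilon\to0$ gives
$$\nabla_\Sigma^2H(e,e)=2\,\mathrm{PV}\!\int_\Sigma\Big[A_Y(e,e)-(\nu_X\cdot\nu_Y)A_X(e,e)+f^2\Big((n+s)\frac{(Y-X)\cdot\nu_Y}{|X-Y|^2}-\operatorname{tr}A_Y\Big)\Big]J.$$
The passage to the limit is uniform in $X$ and in the unit tangent vector $e$. Indeed, the bracket is a smooth function vanishing at $Y=X$, plus $O(|X-Y|^2)$.

Now write $\nu_X\cdot\nu_Y=1-\frac12|\nu_X-\nu_Y|^2$, which produces the term $Sk$, and discard $-f^2\operatorname{tr}A$. Inside $B_\rho(X)$, estimate the remaining $f^2$ term by the last formula in (2.1). Outside $B_\rho(X)$, the remaining integrand is at most $C(\operatorname{tr}A+|X-Y|^{-1})J$. By (2.2) on dyadic annuli, its integral is at most $C\rho^{-2-s}$. ∎

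From now on, $k$ denotes the following function on $\Sigma$.

- **Case $p=1$.** No symmetry is assumed, and $k$ is the largest principal curvature.
- **Case $p\ge2$.** The body is $O(p)$-invariant. At a point with $x\ne0$, put $\omega=x/|x|$. Then $k$ is the largest principal curvature of the meridian $\Sigma\cap(\mathbb R\omega\times\mathbb R^q)$. The remaining principal curvatures, along the $O(p)$-orbit, equal $|\nu_x|/|x|$.

Let $e$ be a principal direction for $k(X)$. If $p\ge2$, suppose that $|\nu_y(X)|\le\delta$ and that $|x|\ge\frac12$ at both $X$ and $Y$. Then $e_x$ is parallel to $\omega_X$ and $|e_x|\le\delta$. So the component of $e$ along the orbit at $Y$ has length at most $\delta|\omega_X-\omega_Y|$. Hence
$$A_Y(e,e)\le k(Y)+C\delta^2\min(|X-Y|^2,1),\qquad|A_Ye|\le k(Y)+C\delta.\tag{3.3}$$
For $p=1$ these inequalities are trivial.

If $k$ first reaches a smooth function $\phi$ at $(X,t)$, then at that point
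$$\dot k\ge\partial_t\phi-H|D\phi|.\tag{3.4}$$

The next proof is in the spirit of the nonlinear maximum principle of Constantin and Vicol [CV].

**Lemma 3.2.** *There is $\delta_0>0$ such that the following holds for $0<\delta\le\delta_0$. Let $K_t$, $-1\le t\le0$, be a smooth convex solution. Suppose that on each $\Sigma_t\cap B_2(X_0)$:*

- *in case $p=1$, $\operatorname{osc}\nu\le\delta$;*
- *in case $p\ge2$, $|x|\ge20$ and $|\nu_y|\le\delta$.*

*Then $k\le C\sqrt\delta$ on $\Sigma_0\cap B_1(X_0)$.*

*Proof.* In both cases $\operatorname{osc}\nu\le\frac12$. For $0<\theta\le1$, let
$$\phi(X,t)=\theta\big[(4-|X-X_0|^2)^{-1}+(1+t)^{-1/\alpha}\big].$$
Suppose $k$ first reaches $\phi$ at $(X,t)$. We show that this forces $\theta\le C_1\sqrt\delta$. The lemma then follows by taking $\theta=2C_1\sqrt\delta$.

Write $k=k(X,t)$ and $\rho=\theta/(100k)$. Then $100\rho$ is at most both $4-|X-X_0|^2$ and $(1+t)^{1/\alpha}$. So $B_{2\rho}(X)\subset B_2(X_0)$, and on $B_{2\rho}(X)$,
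$$\phi\ge ck,\qquad|D^i\phi|\le Ck\rho^{-i}\ \ (i=0,1,2),\qquad|\partial_t\phi|\le Ck\rho^{-\alpha}.$$
Since $k\le1/\rho$ and $\rho\le1$, all principal curvatures there are at most $C/\rho$. Thus Lemma 2.1 applies. With Taylor's formula it gives
$$\mathrm{PV}\!\int_{\Sigma\cap B_\rho(X)}(\phi(Y)-k)J\le C\rho^{-2-s}.$$
It also shows that every term on the right of (3.1), other than the integral, is at most $C\rho^{-2-s}$. By (3.4), $\dot k\ge-C\rho^{-2-s}$.

By (3.3), the function $g(Y)=\phi(Y)+C|X-Y|^2-A_Y(e,e)$ is nonnegative on $\Sigma\cap B_\rho(X)$. So (3.1) yields
$$\int_{\Sigma\cap B_\rho(X)}gJ\le C\rho^{-2-s}.$$

Let $\sigma=\sqrt\delta\,\rho$. Let $\chi$ be a cutoff supported in $B_\sigma(X)$, equal to $1$ on $B_{\sigma/2}(X)$, with $|D\chi|\le C/\sigma$. Then
$$\int_\Sigma g\chi\le C\sigma^{n+s}\rho^{-2-s}\le C\sqrt\delta\,\sigma^{n-1}/\rho .$$
Since $|f|\le2\delta$ on the support of $\chi$, (3.2) and (2.2) give
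$$\int_\Sigma A(e,e)\chi=\int_\Sigma\big(f^2\chi\operatorname{tr}A-f\,e^\top\!\cdot D\chi\big)\le C\delta\sigma^{n-2}=C\sqrt\delta\,\sigma^{n-1}/\rho .$$
The sum of these two integrals is at least $\int_\Sigma\phi\chi\ge c\theta\sigma^{n-1}/\rho$. Hence $\theta\le C_1\sqrt\delta$. ∎

## 4. Proof of Theorem 1

In Steps 1–3, $K_t$ is a smooth convex solution with $B_{2r}\subset K_t\subset B_R$ on some time interval. Constants may also depend on $r$ and $R$. Steps 1 and 2 adapt arguments of [Ts, CSV2] and [JL2].

### Step 1. The speed is bounded

Let $\mathcal Lv=2\,\mathrm{PV}\int_\Sigma(v(Y)-v(X))J+Sv$. The variation formulas [SV; CSV2, §2] are
$$\partial_tH=\mathcal LH,\qquad\partial_t\nu=\nabla_\Sigma H,\qquad\nabla_eH=2\,\mathrm{PV}\!\int_\Sigma e\cdot\nu_Y\,J.$$
With (2.1) they give $\mathcal L(X\cdot\nu)=sH+X\cdot\nabla_\Sigma H$, and so $(\partial_t-\mathcal L)(X\cdot\nu)=-\alpha H$.

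By (2.2) and Cauchy–Schwarz, $H\le CS^{1/2}\rho^{(1-s)/2}+C\rho^{-s}$ for all $\rho>0$. Taking $\rho=S^{-1/\alpha}$ gives $S\ge cH^{1+1/s}$.

At a spatial maximum of $\psi=H/(X\cdot\nu-r)$ we have
$$(X\cdot\nu-r)\,\partial_t\psi\le\psi(\alpha H-rS).$$
Thus $\partial_t\psi\le-c\psi^{2+1/s}$ whenever the maximum is large. It follows that $H\le M$, where $M$ depends only on $r$, $R$ and a lower bound for the elapsed time.

### Step 2. The curvature is bounded above

Let $X\in\Sigma$ and $Z\notin\operatorname{int}K$, with $b=(X-Z)\cdot\nu_X>0$. Consider the right cylinder centred at $Z$ with axis $\nu_X$, height $2b$ and radius $|Z-X|$. It lies in $\Pi$, and at least half of it lies outside $K$. By (2.1),
$$(X-Z)\cdot\nu_X\le CM|Z-X|^{1+s}.$$
Apply this with $Z=Y+|X-Y|\,\frac{\nu_Y-\nu_X}{|\nu_Y-\nu_X|}$, where $Y\in\Sigma$. The result is
$$|\nu_X-\nu_Y|\le CM|X-Y|^s.$$
Lemma 3.2 with $p=1$, applied at a small scale, now bounds all principal curvatures in terms of $r$, $R$ and the elapsed time.

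### Step 3. The curvature is bounded below

Suppose $H\le M$ for $t\ge t_1$, and let constants depend on $M$ too. Let $O_\theta$ be a rotation through an angle $\theta\in(0,1)$ in a two-plane through the origin. We claim that, for a large $Q$ independent of the rotation,
$$\tfrac12(O_\theta K_t+O_{-\theta}K_t)\subset(1+\mu(t))K_t,\qquad\mu(t)=\frac{Q\theta^2}{t-t_1}.\tag{4.1}$$

The inclusion is strict for $t$ near $t_1$. At a first contact we have
$$\tfrac12(X_++X_-)=(1+\mu)X,$$
where $X_\pm\in\partial(O_{\pm\theta}K_t)$ and $X\in\Sigma_t$ have a common normal $\nu$. Write $H_\pm$ and $\ell_\pm$ for the curvatures and chord lengths at $X_\pm$. Comparing normal velocities gives
$$\tfrac12(H_++H_-)\le(1+\mu)H(X)+R|\mu'|.$$
On the other hand, $(1+\mu)\ell(X,\cdot)\ge\frac12(\ell_++\ell_-)$, and $\ell^{-s}$ is uniformly convex on $(0,2R]$. Hence
$$\tfrac12(H_++H_-)\ge(1+\mu)^{-s}H(X)+c\|\ell_+-\ell_-\|_{L^2}^2.$$
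Comparison with $B_R$ shows $t-t_1\le C$. The last two inequalities therefore give
$$\|\ell_+-\ell_-\|_{L^2}\le C\sqrt Q\,\theta/(t-t_1).$$

The centroids $b_\pm$ of $O_{\pm\theta}K_t$ satisfy $|b_+-b_-|\le2R\theta$, and
$$|K_t|\,(b_\pm-X_\pm)=\frac1{n+1}\int_{\omega\cdot\nu<0}\ell_\pm^{\,n+1}\,\omega\,d\omega .$$
Hence $|X_+-X_-|\le C(1+\sqrt Q)\theta/(t-t_1)$.

Finally, $O_{\mp\theta}X_\pm\in K_t$, so
$$X\cdot\nu\ge\tfrac12(O_{-\theta}X_++O_\theta X_-)\cdot\nu\ge(1+\mu)X\cdot\nu-\theta|X_+-X_-|-C\theta^2 .$$
Thus $\mu r\le\theta|X_+-X_-|+C\theta^2$, which gives $Q\le C(1+\sqrt Q)$. This is false for large $Q$, so (4.1) holds.

By (4.1), the second differences of the support function along great circles are at most $C\theta^2/(t-t_1)$. The support function is convex, so it is $C^{1,1}$ on the sphere. The inverse Gauss map is therefore Lipschitz, and the principal curvatures are positive.

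### Step 4. Existence, uniqueness and continuity

The bodies of a convex solution are nested. If their inradius does not tend to zero, they contain a fixed ball, and Step 2 and (ST) extend the solution. So the inradius tends to zero at the maximal time. This time is finite, by comparison with a ball.

Given $K$, approximate it from inside by smooth convex bodies. By comparison with an inner ball, their solutions exist on a common interval and contain a common ball. By Step 2 and (ST), a subsequence converges smoothly for $t>0$. The limit lies in $K$, and it contains each interior point of $K$ for a short time. So it starts from $K$.

Uniqueness follows from comparison. If $\lambda^{-1}K\subset L\subset\lambda K$, comparison also gives
$$\lambda^{-1}K_{\lambda^\alpha t}\subset L_t\subset\lambda K_{t/\lambda^\alpha}.$$
This proves the continuity of $T$ and of $(K,t)\mapsto K_t$. Step 2 and (ST) upgrade the latter to smooth convergence for $t>0$.

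By scaling, $K_{a^\alpha}=a(K/a)_1$. So Lemma 2.2 gives
$$K_{a^\alpha}+L_{b^\alpha}\subset(K+L)_{(a+b)^\alpha}.$$
This proves the inequality for $T$. Taking $L=K$ shows that the support function of $K_{a^\alpha}$ is concave in $a$. Its derivative in $a$ is $-\alpha a^sH$, which proves the monotonicity of $t^{s/\alpha}H$. For the analogous link between concavity and Harnack inequalities in local flows, see [BL].

### Step 5. Contraction to a point

Place the origin in $\bigcap_tK_t$, and let $t_0=T/2$. By (4.1), there is $Q$ such that
$$\tfrac12(O_\theta K_{t_0}+O_{-\theta}K_{t_0})\subset\lambda K_{t_0},\qquad\lambda=1+Q\theta^2,$$
for all the rotations above. For $t$ close to $T$, take $\theta=\sqrt{T-t}$. By Lemma 2.2,
$$\tfrac12(O_\theta K_t+O_{-\theta}K_t)\subset\lambda K_{t'},\qquad t'=t_0+\frac{t-t_0}{\lambda^\alpha},\qquad T-t'\le C_K\theta^2 .$$

Let $X\in K_t$. Since $0\in K_t$, the body $\lambda K_{t'}$ contains $0$ and $\frac12O_{\pm\theta}X$ for every rotation plane containing $X$. The convex hull of these points is a cone with inradius at least $c\theta|X|$. Comparison with a ball gives $(c\theta|X|)^\alpha\le C_K\theta^2$. Thus
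$$|X|\le C_K\theta^{2/\alpha-1}=C_K(T-t)^{\frac{1-s}{2(1+s)}}.$$
This completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

Fix $1\le p\le n-1$, and place $X_K$ at the origin. If $p\ge2$, all bodies in this section are $O(p)\times\{\pm I\}$-invariant.

An *axial disc* means $\{0\}\times B_r^q$ if $p\ge2$. If $p=1$, it means any $(n-1)$-dimensional disc centred at the origin. Define the scale-invariant flatness
$$F(t)=\frac{\text{largest radius of an axial disc in }K_t}{a(t)}.$$
Width and inradius of a convex body are comparable. So comparison with slabs and balls gives $ca(t)\le w(K_t)\le Ca(t)$. Rotations of coordinates below are needed only when $p=1$.

**Lemma 5.1.** *For each $\theta>0$ there is $L$ with the following property. If $K\supset X_0+B_b^p\times B^q_{Lb}$, then*
$$K_t\supset X_0+B^p_{b(t)}\times\{0\},\qquad b(t)^\alpha=b^\alpha-(1+\theta)\alpha c_pt,$$
*as long as $b(t)>0$.*

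*Proof.* Let $E=\{X\cdot MX\le1\}$ with $M=\operatorname{diag}(I_p,L^{-2}I_q)$ and $L\ge1$. Its support function is $h=(|\nu_x|^2+L^2|\nu_y|^2)^{1/2}\ge1$. As in [CN1], its chords have length $2|\omega\cdot\nu|/(h\,\omega\cdot M\omega)$. Hence
$$\frac Hh=h^{s-1}I_L(\nu),\qquad I_L(\nu)=\frac{2^{-s}}s\int_{S^{n-1}}|\omega\cdot\nu|^{-s}(\omega\cdot M\omega)^s\,d\omega .$$
As $L\to\infty$, $I_L$ converges uniformly to a continuous function that equals $c_p$ where $\nu_y=0$. Away from $\nu_y=0$, the factor $h^{s-1}$ tends to zero. So $H\le(1+\theta)c_ph$ for large $L$, and $X_0+b(t)E$ is an inner barrier. ∎

**Lemma 5.2.** *Let $K^j$ be bodies with $a(0)=1$, containing $q$-dimensional discs of radii $L_j\to\infty$. The discs are axial if $p\ge2$ and arbitrary if $p=1$. Then, after rotations, $K^j\subset\mathcal Z_{1+o(1)}$, and $K^j$ eventually contains each compact subset of $\operatorname{int}\mathcal Z_1$.*

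*Proof.* First let $p\ge2$, and let $b_j$ be the radius of the section $K^j\cap\{y=0\}$. By symmetry and convexity, $K^j\subset\mathcal Z_{b_j}$. Comparison gives $b_j\ge1$. Also $K^j\supset B^p_{(1-\mu)b_j}\times B^q_{\mu L_j}$ for each $\mu\in(0,1)$. The extinction time is fixed, so Lemma 5.1 forces $b_j\to1$. Both claims follow.

Now let $p=1$. Let $2b_j$ be the length of a longest chord perpendicular to the disc. Then $K^j$ contains the right cylinder $(1-\mu)\,\text{chord}+\mu\,\text{disc}$, so again $\limsup b_j\le1$.

The body $K^j-K^j$ contains the centred ball of radius $w(K^j)$, so $w(K^j)\le2b_j$. After a rotation, $K^j\subset\{|x-x_j|\le b_j\}$ for some $x_j$. Comparison gives $b_j\to1$ and
$$K^j_t\subset\{|x-x_j|\le b_j(t)\},\qquad b_j(t)^\alpha=b_j^\alpha-\alpha c_1t .$$
Every chord of $K^j_t$ in direction $\omega$ has length at most $2b_j(t)/|\omega_x|$. By (2.1),
$$H\ge c_1b_j(t)^{-s}=-b_j'(t)\quad\text{everywhere on }\partial K_t^j.\tag{5.1}$$
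The support function decreases at rate $H$ and vanishes at time $T$. Hence it is at least $b_j-b_j(T)=1-o(1)$ at time $0$. So $K^j\supset B_{1-o(1)}$ and $x_j\to0$.

It remains to show that $K^j\supset\{0\}\times B^q_L$ eventually, for each fixed $L$. Suppose this fails along a subsequence. Then there is a boundary point $(0,y)$ with $|y|\le L$. A unit outer normal $\xi$ there satisfies $\frac12\le y\cdot\xi_y\le L|\xi_y|$. Since $|x|\le2$ on $K^j$, a rotation in $y$ gives $K^j\subset\{y_1\le5L\}$.

Let $(u(t),0)$, with $u(t)>0$, be the boundary point of $K^j_t$ on the $x$-axis. Let $t\le T/2$, and consider directions with $\omega_{y_1}>\frac12$ and $-\frac1{80L}<\omega_x<0$. The ray from this point in direction $\omega$ leaves $K_t^j$ within distance $10L\le1/(8|\omega_x|)$. It stays in the slab for a distance of at least $1/(4|\omega_x|)$. So these chords have length at most $(2b_j(t)-\frac18)/|\omega_x|$.

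Thus, at this point, (5.1) improves by an additive constant $c(L)>0$ for $t\le T/2$. Since $-u'\ge H$, integration gives $u(0^+)\ge1-o(1)+c(L)T/2$. This contradicts $K^j\subset\mathcal Z_{1+o(1)}$. ∎

The main step is the following improvement of flatness.

**Proposition 5.3.** *Let $0<\gamma<(1-s)/2$ and $R\ge1$. There is $L_*$ such that $F(0)\ge L_*$ implies*
$$F(t)\ge R\,\big(a(0)/a(t)\big)^\gamma\qquad\text{for all }0\le t<T.$$

*Proof.* Normalise $a(0)=1$. We choose $\eta>0$ small, then enlarge $R$ depending on $\eta$, and finally choose $L_*$ large. The constants $C$ do not depend on these choices. Put
$$d(t)=R\,a(t)^{1-\gamma},\qquad\phi(X,t)=\frac{\eta\,a(t)}{d(t)^2}\Big(1-\frac{|X|^2}{d(t)^2}\Big)^{-2}.$$
Call a time $t$ *good* if both of the following hold:

1. $K_t$ contains an axial disc of radius $2d(t)$;
2. $k<\phi$ on $\Sigma_t\cap\{|X|<d(t)\}$.

For $p\ge2$, condition 1 keeps this part of $\Sigma_t$ away from $x=0$, so $k$ is defined there.

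Let $N=10^4$, and define $t_m$ by $a(t_m)=\frac12N^{-m}$. We prove by induction on $m\ge1$ that all times in $[t_0,t_m]$ are good.

**Start of the induction.** Let $L_*\to\infty$. By Lemmas 5.1 and 5.2 and comparison with cylinders, the solution converges, after rotation, to the shrinking cylinder. The convergence is locally uniform in $\mathbb R^n\times[0,T)$. By convexity the normals converge too. Lemma 3.2 then gives $k\to0$ locally uniformly for $t_0\le t\le t_1$.

So for large $L_*$, condition 1 holds on $[0,t_1]$ and condition 2 holds on $[t_0,t_1]$.

**Inductive step for condition 1.** Suppose all times in $[t_0,t_m]$ are good, and let $t\in[t_m,t_{m+1}]$. The time $t'$ with $a(t')=Na(t)$ is good. Rescale so that $a(t)=1$, and write $d=d(t)$. Then
$$d\ge R,\qquad d(t')=N^{1-\gamma}d\ge100d.$$
We claim that, after a rotation,
$$B^p_{a(\tau)-C\eta}\times B^q_{4d}\subset K_\tau\subset\mathcal Z_{a(\tau)+C\eta}\qquad\text{for }t'\le\tau\le t.\tag{5.2}$$

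Since $F(t')\ge R$ and $R$ is large, Lemma 5.2 gives
$$B^p_{(1-\eta)N}\times B^q_N\subset K_{t'}\subset\mathcal Z_{(1+\eta)N}.$$
The outer inclusion in (5.2) follows by comparison.

Write $\Sigma_{t'}$ near $y=0$ as $|x|=u(y)$. For $p=1$ there are two such functions, one for each sheet. Each $u$ is concave, with
$$u\le(1+\eta)N,\qquad u(0)\ge(1-\eta)N,\qquad|\nabla u(0)|\le2\eta.$$
Suppose that $u\ge N/2$ and $|\nabla u|\le1$ on $B_r^q$, for some $r\le5d$. The graph over $B^q_r$ lies in $B_{d(t')/2}$, so condition 2 at time $t'$ gives $|D^2u|\le C\eta/d^2$. Hence on $B_r^q$,
$$|\nabla u|\le C\eta,\qquad u(y)\ge2u(0)-u(-y)-C\eta\ge N-C\eta .$$
These bounds improve the assumed ones. By continuity in $r$, they hold on $B^q_{5d}$.

Thus $K_{t'}\supset B^p_{N-C\eta}\times B^q_{5d}$. Apply Lemma 5.1 with $\theta=\eta$ and centres in $\{0\}\times B^q_{4d}$. This gives the inner inclusion in (5.2). In particular, condition 1 holds at time $t$.

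**Inductive step for condition 2.** Suppose $k$ first reaches $\phi$ at $(X,t)$, with $t\in(t_m,t_{m+1}]$. Rescale and rotate as above. By (5.2) and concavity,
$$|\nu_y|\le\delta:=C\eta/d\quad\text{on }\Sigma_\tau\cap\{|y|\le3d\},\qquad t'\le\tau\le t .$$
Lemma 3.2, at a small fixed scale, gives $k\le Cd^{-1/2}$ on $\Sigma_t\cap\{|y|\le2d\}$. So Lemma 2.1 applies at $X$ at a small fixed scale. In particular $H(X)\le C$.

Write $k=k(X,t)=\phi(X,t)$ and $\rho=(d-|X|)/4$. The formula for $\phi$ gives
$$k\ge\frac\eta{d^2},\qquad k\ge\frac{\eta}{64\rho^2},\qquad|D^i\phi|\le Ck\rho^{-i}\ \text{ on }B_\rho(X)\quad(i=0,1,2).$$
Since $k\le Cd^{-1/2}$, it follows that $\rho\ge c\sqrt\eta\,R^{1/4}$.

Let $o(1)$ denote quantities that are made arbitrarily small by taking first $\eta$ small and then $R$ large. We have
$$k+\rho^{-1}=o(1),\qquad\delta^2\le C\eta k=o(1)k,\qquad\rho^{-2-s}\le C\eta^{-1}\rho^{-s}k=o(1)k .$$
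Thus the first and last terms on the right of (3.1) are $o(1)k$. We estimate the other three.

*The integral.* Use (3.3), the inequality $k(Y)\le\phi(Y)$, Taylor's formula, Lemma 2.1 and (2.2). They give
$$\mathrm{PV}\!\int_{\Sigma\cap B_\rho(X)}\big(A_Y(e,e)-k\big)J\le Ck\rho^{-1}+Ck\rho^{-2}\rho^{1-s}+C\delta^2=o(1)k .$$

*The term containing $f$.* We have $f(X)=0$. On $\Sigma_t\cap B_\rho(X)$ we have $|f|\le2\delta$ and $|\nabla_\Sigma f|=|Ae|\le C(k+\delta)$. Use the gradient bound for $Y$ within a small fixed distance of $X$, and the bound on $|f|$ elsewhere. This gives
$$f(Y)^2/|X-Y|^2\le C(k+\delta)^2=o(1)k.$$

*The term $Sk$.* By Lemma 2.1 and (2.2), the regions $|X-Y|<\varepsilon$ and $|X-Y|>1/\varepsilon$ contribute $O(\varepsilon^{1-s})$ to $S$. In the remaining region, $\Sigma_t$ is $o(1)$-close to $\partial\mathcal Z_1$ in $C^1$. Hence $S=sc_p+o(1)$.

Altogether, (3.1) gives
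$$\dot k\le(sc_p+o(1))\,k .$$

On the other hand, $a'(t)=-c_p$, and $a/d^2$ is a constant multiple of $a^{2\gamma-1}$. The last factor in $\phi$ increases with time. So (3.4) gives
$$\dot k\ge\big((1-2\gamma)c_p-C/\rho\big)k .$$
Since $1-2\gamma>s$, the two bounds are incompatible. This completes the induction. Condition 1, now valid for all $t$, proves the proposition. ∎

**Proof of Theorem 2.** Apply the proposition with $\gamma=(1-s)/4$ and $R=1$. If $\Lambda$ is large, Lemma 5.2 shows that either hypothesis of the theorem gives $F(0)\ge L_*$. So $F(t)\to\infty$.

Restarting at a later time, we may apply the proposition with any $\gamma<(1-s)/2$. This yields discs of radius at least a constant times $(T-t)^{(1-\gamma)/\alpha}$. The exponent tends to $\frac12$ as $\gamma\uparrow(1-s)/2$, which proves the last assertion of the theorem.

By Lemma 5.2, $K_t/a(t)\to\mathcal Z_1$, up to rotations when $p=1$. In that case, let $\xi(t)$ be the unit normal of the approximating slab. For $t$ near $T$ we have $K_t\subset\{|X\cdot\xi(t)|\le2a(t)\}$.

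If $\tau\ge t$ and $a(\tau)\ge a(t)/2$, the largest axial disc of $K_\tau$ lies in the slabs for both times. So the lines spanned by $\xi(t)$ and $\xi(\tau)$ make an angle of at most $C/F(\tau)$. These angles are summable over dyadic values of $a$, so the direction of the slab converges.

Finally, suppose the blow-up of $K$ is a slab. Then some $K_t$ contains in its interior an $(n-1)$-dimensional disc of radius greater than $\Lambda w(K_t)$. By Theorem 1 this persists for nearby bodies, which proves openness. ∎

## 6. Proof of Theorem 3

We use the following result of Cesaroni and Novaga [CN1, Theorem 4.1 and Corollary 4.2].

**(CN)** *Let $s>s_*(n)$. If the initial boundary is a radial graph over a sphere with sufficiently small $C^{2,\eta}$ norm $\varepsilon$, then the flow shrinks to a point. The rescaled boundary $(T-t)^{-1/\alpha}(\Sigma_t-X_K)$ stays within distance $C\varepsilon(1-t/T)^{c}$ of the round shrinker.*

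### A compact phase space

Let $\mathcal C$ be the set of $O(p)\times O(q)$-invariant seminorms on $\mathbb R^n$ whose mean over $S^{n-1}$ is $1$. These are uniformly bounded and uniformly Lipschitz on the sphere. So $\mathcal C$ is a compact convex subset of $C(S^{n-1})$.

The kernel of such a seminorm is an invariant subspace. Hence exactly two elements of $\mathcal C$ fail to be norms. They are the multiples $P_1$ of $|x|$ and $P_2$ of $|y|$, and they represent the two cylinders. Every other element corresponds, through its unit ball, to a dilation class $[K]$ of invariant convex bodies. Let $P_0$ be the class of the ball.

For $\tau\ge0$ define
$$\Phi_\tau[K]=\big[K_{(1-e^{-\tau})T(K)}\big],\qquad\Phi_\tau P_1=P_1,\qquad\Phi_\tau P_2=P_2.$$
By Theorem 1, $\Phi$ is a semiflow on $\mathcal C$, and it is jointly continuous away from $P_1$ and $P_2$.

### Three attractors

Let $b_x$ and $b_y$ be the radii of $K\cap\{y=0\}$ and $K\cap\{x=0\}$, and put $m=b_y/b_x$. The ratio $m$ extends continuously to a map $\mathcal C\to[0,\infty]$. It equals $\infty$ only at $P_1$ and $0$ only at $P_2$.

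The body $K$ lies between the convex hull of these two sections and their product. So $T^{1/\alpha}$ is comparable to $\min(b_x,b_y)$, and
$$cm\le F\le C\max(m,1/m).$$
Let $R$ be large. If $m(K)$ is sufficiently large, Proposition 5.3 and continuity in time give
$$m(\Phi_\tau[K])\ge cRe^{\gamma\tau/\alpha}\qquad\text{for all }\tau\ge0.$$
Thus $P_1$ is asymptotically stable. Its stability also implies that $\Phi$ is jointly continuous at $P_1$. Exchanging the roles of $x$ and $y$ gives the same conclusions for $P_2$.

By Theorem 1, a body Hausdorff-close to a ball is $C^3$-close to a ball after a fixed short time. So (CN) shows that $P_0$ is asymptotically stable too.

### A fourth equilibrium

Choose small relatively open balls $U_i\subset\mathcal C$ about $P_i$, for $i=0,1,2$. Take their closures disjoint and contained in the respective basins of attraction. By stability and compactness, $\Phi_\tau\to P_i$ uniformly on $\overline{U_i}$ as $\tau\to\infty$.

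We use the fixed point index on the compact convex set $\mathcal C$ [Am, §11]. It is additive and homotopy invariant, and a constant map has index $1$ on any open set containing its value.

For $\tau>0$, the map $\Phi_\tau$ has no fixed point on $\partial U_i$, because orbits starting there converge to $P_i$. So its index on $U_i$ is independent of $\tau>0$. For large $\tau$ it maps $\overline{U_i}$ into the convex set $U_i$. The linear homotopy to the constant map $P_i$ then shows that this index is $1$.

The index on all of $\mathcal C$ is also $1$, again by a linear homotopy. Hence, for every $\tau>0$, the index of $\Phi_\tau$ on $\mathcal C\setminus\bigcup_i\overline{U_i}$ is $1-3=-2$. So $\Phi_\tau$ has a fixed point $g_\tau$ outside $\bigcup_iU_i$.

Take $\tau_j\downarrow0$ such that $g_{\tau_j}\to g$. Then $g\notin\bigcup_iU_i$. Each $g_{\tau_j}$ is fixed by $\Phi_{\lfloor\tau/\tau_j\rfloor\tau_j}$. Passing to the limit gives $\Phi_\tau g=g$ for all $\tau\ge0$.

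Therefore $g=[K]$ for a convex body $K$ that is not a ball, and each $K_t$ is a dilate of $K$. Comparing extinction times gives $K_t=(1-t/T)^{1/\alpha}K$. By Theorem 1, $K$ is smooth and uniformly convex. After scaling to $T=1$, it satisfies $H=X\cdot\nu/\alpha$.

### Distinctness

Since $K$ is not a ball, the identity component of its symmetry group is not transitive on $S^{n-1}$. Its orbits therefore have dimension at most $n-2$. So its orbits through points with $x\ne0$ and $y\ne0$ coincide with those of $SO(p)\times SO(q)$. These are components of $S^{p-1}\times S^{q-1}$, whose topology determines $\{p,q\}$. Hence different values of $p\le n/2$ give noncongruent shrinkers. ∎
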